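\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ld}{\operatorname{load}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\br}{\mathsf b}
\newcommand{\tmix}{t_{\mathrm{mix}}}
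\title{Optimal Mixing of Glauber Dynamics for Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove two mixing bounds for single-edge Glauber dynamics of the
monomer--dimer model. Both hold on every simple graph with $n$ vertices and
$m$ edges, whatever its degrees.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{Optimal mixing.} At every fixed activity $\lambda>0$, the
modified log--Sobolev constant is $\Omega_\lambda(1/m)$ and the mixing time
is $O_\lambda(m\log(n/\varepsilon))$. This order is best possible.
\item \textbf{Polynomial dependence on the activity.} For $\lambda\ge1$, the
mixing time is $O(\lambda^4m\log^5(\lambda n)\log(\lambda n/\varepsilon))$.
\end{enumerate}
The previous near-linear bound, due to Miao and Yin, has order $m\log^2n$
with a constant exponential in $\lambda$. Each of our results answers a
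question from their paper. The first follows from a general entropy criterion
that needs no marginal lower bound, together with an estimate on third-order
monomer interactions. The second uses martingale cancellation along
alternating paths.
\end{abstract}

\section{Introduction}

The monomer--dimer model with activity $\lambda>0$ on a simple graph
$G=(V,E)$ gives each matching $M$ the probability
\[
 \mu(M)=\lambda^{|M|}/Z,
\]
where $Z$ is the partition function. Put $n=|V|$ and $m=|E|\ge1$. A step of
\emph{Glauber dynamics} picks a uniformly random edge and redraws its state
from $\mu$, given the states of the other edges. The mixing time
$\tmix(\varepsilon)$ is the number of steps needed to come within total
variation distance $\varepsilon$ of $\mu$ from every initial matching. The
Dirichlet form of the chain is $\cE/(m(1+\lambda))$, where
\begin{equation}\label{eq:form}
 \cE(f,g)=\E_\mu\sum_{e\in M}\bigl(f(M)-f(M-e)\bigr)\bigl(g(M)-g(M-e)\bigr).
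\end{equation}
We write $\Ent_\mu f=\E_\mu[f\log f]-\E_\mu f\log\E_\mu f$.

Jerrum and Sinclair~\cite{JS89} showed that this model can be sampled in
polynomial time. Near-linear time on all graphs was reached only recently.
Using covariance estimates of Chen, Chen, and Zhang~\cite{CCZ26}, Miao and
Yin~\cite[Theorem 1.1]{MY26} proved
\begin{equation}\label{eq:MY}
 \tmix(\varepsilon)=O_\lambda\bigl(m[\log^2n+\log(1/\varepsilon)]\bigr).
\end{equation}
We improve the dependence of this bound on $n$ and on $\lambda$.

\paragraph{Optimal mixing.}
On a graph with $\Omega(n)$ isolated edges, coupon collecting forces
$\Omega_\lambda(m\log n)$ steps. An upper bound of this order is known for
bounded degree~\cite{CLV21}. The additional logarithm in \eqref{eq:MY} comes
from the log--Sobolev inequality (LSI)
$\Ent_\mu(g^2)\le O_\lambda(\log n)\cE(g,g)$. That inequality is sharp, as
the indicator of a perfect matching of $K_n$ shows. Miao and Yin
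\cite[Section 7]{MY26} therefore raised the following problem.
\emph{Does the modified log--Sobolev inequality \textup{(MLSI)} hold with a
constant independent of the graph?}

It does, and the optimal mixing time follows.

\begin{theorem}[Optimal mixing]\label{thm:optimal}
For every simple graph, every $\lambda>0$, and every positive function $f$
on matchings,
\begin{equation}\label{eq:mlsi}
 \Ent_\mu f\le \ee^{O(1+\lambda)}\,\cE(f,\log f).
\end{equation}
Consequently, for $0<\varepsilon\le1/2$,
\[
 \tmix(\varepsilon)=O_\lambda\bigl(m\log(n/\varepsilon)\bigr).
\]
Inequality \eqref{eq:mlsi} also holds when the edges have arbitrary
activities in $(0,\lambda]$.
\end{theorem}

\paragraph{Polynomial dependence on the activity.}
The constant obtained in \eqref{eq:MY} is $\ee^{\Theta(\lambda)}$ for large
$\lambda$, so that bound is near-linear only for $\lambda=O(\log\log n)$.
The known bounds that are polynomial in $\lambda$ lose powers of $n$ or of
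the maximum degree~\cite{JS89,CFJMYZ25}. This is the subject of a second
problem in \cite[Section 7]{MY26}.
\emph{Is the mixing time near-linear in $m$ and polynomial in $\lambda$ at
the same time?}

The answer is again positive.

\begin{theorem}[Polynomial dependence on the activity]\label{thm:poly}
For every simple graph, every $\lambda\ge1$, and every real function $g$ on
matchings,
\begin{equation}\label{eq:lsi}
 \Ent_\mu(g^2)\le O\bigl(\lambda^3\log^5(\lambda n)\bigr)\,\cE(g,g).
\end{equation}
Consequently, for $0<\varepsilon\le1/2$ and with an absolute implied constant,
\[
 \tmix(\varepsilon)
 =O\bigl(\lambda^4m\log^5(\lambda n)\log(\lambda n/\varepsilon)\bigr).
\]
\end{theorem}

An update takes constant time. After $O(n+m)$ initialization, both theorems
therefore give approximate samplers with the stated running times.

\subsection{A general entropy criterion from pair correlations}

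Edge marginals can be polynomially small, so a proof of
Theorem~\ref{thm:optimal} cannot afford any dependence on them. We use a
criterion with no such dependence.

Let $\mu$ be positive on a downward-closed family $\Omega$ of subsets of a
finite set, and define $\cE$ as in \eqref{eq:form}. For $S\in\Omega$ and
$0\le t<1$, let
\[
 \mu_t^S(T)\propto(1-t)^{|T|}\mu(S\cup T),\qquad T\cap S=\varnothing.
\]
For a law $\pi$ on sets, let $\pi_i$ and $\pi_{ij}$ be the probabilities of
containing $i$ and of containing both $i$ and $j$, with the convention
$\pi_{ii}=0$. The \emph{pair-correlation matrix} is
$W_\pi(i,j)=\pi_{ij}/(\pi_i\pi_j)-1$, indexed by the coordinates with positive
marginal.

\begin{theorem}[MLSI from pair correlations]\label{thm:criterion}
Let $\kappa>0$, $a\ge0$, and let $\beta:[0,1)\to[0,\infty)$ satisfy
$I:=\int_0^1\frac{\beta(t)}{1-t}\,dt<\infty$. Assume the following.
\begin{enumerate}[label=\textup{(\roman*)}]
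\item $\mu(S+i)\le\kappa\mu(S)$ for all $S\in\Omega$ and $i\notin S$.
\item For every $\pi=\mu_t^S$ and every law $\tilde\pi$ with the same
support, the vector $\delta_i=\tilde\pi_i-\pi_i$ satisfies
\[
 \delta^{\mathsf T}W_\pi\delta\le a\|\delta\|_2^2+\beta(t)\KL(\tilde\pi\|\pi).
\]
\end{enumerate}
Then $\Ent_\mu f\le(1+2a)\,\ee^{4a\kappa+I}\,\cE(f,\log f)$ for every $f>0$.
\end{theorem}

The spectral-stability hypothesis of \cite{MY26} bounds the same quadratic
form by a multiple of $\sum_i\delta_i^2/\pi_i$. That sum can be much larger
than the relative entropy when some $\tilde\pi_i/\pi_i$ is large. Condition
(ii) asks for control in this range as well.

\subsection{Technical overview}

\paragraph{Optimal mixing.}
Reveal the edges of a random matching at independent uniform times. The rate
at which this produces relative entropy is at most $\cE(f,\log f)$ at the
final time. The only negative term in its derivative is a multiple of
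$\delta^{\mathsf T}W\delta$. This leads to Theorem~\ref{thm:criterion}.

To verify (ii) at small activity, we split the correlation of two edges into
the four correlations between their endpoints and a remainder. The central
estimate, Lemma~\ref{lem:third}, says that third-order monomer interactions
have total size $O(\lambda)$ when summed over \emph{any} fractional matching.
It controls the remainder, and it also implies that the endpoint part is
negative definite. The latter fact gives Poisson tails for edge counts at
every activity, which lets us pass from small to arbitrary $\lambda$.

\paragraph{Polynomial dependence on the activity.}
Here we bound the entropy production directly by the Dirichlet form, so that
losses add instead of multiplying. Conditioning a vertex to be unmatched
changes the matching along one alternating path. Cauchy--Schwarz along this
path loses its length, which can be of order $\sqrt{\lambda n}$. We instead
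write the increments as a forward martingale, a backward martingale, and
drift terms, and lose only $O(\lambda)$. The resulting flow may overload
vertices with unusually many unmatched neighbors. We correct this by
temporarily matching one of the most loaded vertices to a random neighbor off
the path. These steps control monomer marginals. Revealing a random set of
monomers then transfers the control to edge marginals.

\subsection{Related work}

\paragraph{Sampling matchings.}
For maximum degree $\Delta$, Chen et al.~\cite{CFJMYZ25} proved
$\widetilde O_\lambda(\Delta^2m)$ mixing for the Jerrum--Sinclair chain and
$\widetilde O_\lambda(\Delta^3m)$ for Glauber dynamics. Relaxation time
$O_\lambda(m)$ was obtained for $\lambda<1$ in \cite{CCCYZ25} and for all
$\lambda$ in \cite{CCZ26}. To our knowledge, \eqref{eq:MY} is the best
previous mixing bound on general graphs. Our Lemma~\ref{lem:cov} is the
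covariance bound of \cite{CCZ26}; Appendix~\ref{app:cov} proves the form we
need by the method of \cite{CCZ26} and \cite[Appendix A]{MY26}.

\paragraph{Entropy criteria.}
The revealing process is the localization scheme~\cite{CE22} behind field
dynamics~\cite{CFYZ21}. It is also a version of the Poisson--F\"ollmer
process, used in \cite{ALS} to prove Wu's inequality. The closest result to
Theorem~\ref{thm:criterion} is the MLSI of Chen and Wang~\cite{CW26} for
ultra-log-concave laws, which on set systems is the case $a=\beta=0$.
Matchings are not in this class at any activity, even on a three-edge path.
The criteria in \cite{CLV21,CFYZ22} assume marginal bounds or marginal
stability.

\paragraph{Paths and martingales.}
Section~\ref{sec:poly} uses the path encoding of \cite{JS89}, and the flipping
coupling and additive local-to-global principle of \cite{CFJMYZ25}. The
forward--backward decomposition is due to Lyons and Zheng~\cite{LZ88}; see
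\cite{NPSS06} for reversible chains in discrete time. Our path is
self-avoiding and not Markovian, so it has additional drift terms that must
be estimated. The exchange rates arising there are those of the learned chain
in \cite[Section 6]{MY26}. Decorrelation by random pinning goes back to
\cite{Mon08,RT12}.

\section{Preliminaries}

The symbol $\lesssim$ hides absolute constants. Put $\phi(x)=x\log x-x+1$.
We use the elementary bounds
\begin{equation}\label{eq:phi}
 \frac{(x-1)^2}{2\max\{1,x\}}\le\phi(x)\le(x-1)\log x,\qquad
 (\sqrt x-1)^2\le\phi(x)\lesssim(1+\log_+x)(\sqrt x-1)^2,
\end{equation}
and the variational inequality
\begin{equation}\label{eq:DV}
 \KL(\nu\|\mu)\ge\E_\nu F-\log\E_\mu\ee^F.
\end{equation}

\subsection{Functional inequalities and mixing}

An MLSI controls the continuous-time chain. The next lemma makes the passage
to discrete time explicit.

\begin{lemma}[From MLSI to mixing]\label{lem:mixing}
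If $\Ent_\mu f\le A\,\cE(f,\log f)$ for all $f>0$, where $A\ge1$, then
$\tmix(\varepsilon)=O_\lambda(Am\log(n/\varepsilon))$.
\end{lemma}
\begin{proof}
Let $P$ be the Glauber kernel and $h=\min\{1,\lambda\}/(1+\lambda)\le1/2$.
Every matching has probability at least $h^m$. The kernel $\ee^{s(P-\mathrm{Id})}$
contracts relative entropy by the factor $\exp(-s/(Am(1+\lambda)))$. By
Pinsker's inequality, its distance from $\mu$ is at most $1/(8\sqrt m)$ for all
$s\ge s_0=O_\lambda(Am\log(2m))$.

Since $P(M,M)\ge h$, we can write $P=h\,\mathrm{Id}+(1-h)Q$, where $Q$ is a
kernel preserving $\mu$. Thus $P^k$ makes a $\operatorname{Bin}(k,1-h)$ number
of $Q$-steps. Put $\sigma^2=kh(1-h)$. By translated Poisson
approximation~\cite{Rol07}, this binomial law is within total variation
distance $(2+\sigma)/\sigma^2$ of the law of
$\lfloor k(1-h)^2\rfloor+Y$, with $Y$ Poisson of mean in $[\sigma^2,\sigma^2+1)$.
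Also $\E Q^Y=\ee^{s(P-\mathrm{Id})}$ for some $s\ge hk$. Hence for some
$k=O_\lambda(Am\log(2m))$, the worst-case distance $d(k)$ of $P^k$ from $\mu$
is at most $1/(4\sqrt m)$. The lemma follows from
$d(jk)\le(2d(k))^j\le(4m)^{-j/2}$.
\end{proof}

We also need a standard argument for entropic independence~\cite{AJKPV22},
with a restricted range of fields.

\begin{lemma}[From covariance to entropy]\label{lem:tilt}
Let $X$ be a $\{0,1\}$-valued random vector with means $\pi_i>0$ under $\mu$,
and let $b\in[0,\infty]$. Suppose $\Cov(X)\preceq\Gamma\Diag(\E X)$ under the
tilt of $\mu$ by $\ee^{\langle c,X\rangle}$ whenever $\max_ic_i\le b$. Then,
for these $c$,
\[
 \log\E_\mu\ee^{\langle c,X\rangle}\le\Gamma^{-1}\sum_i\pi_i(\ee^{\Gamma c_i}-1).
\]
If $\E_\nu X_i=y_i\pi_i>0$, then
$\sum_{i:\,y_i\le\ee^{\Gamma b}}\pi_i\phi(y_i)\le\Gamma\KL(\nu\|\mu)$.
\end{lemma}
\begin{proof}
In the variables $s_i=\ee^{\Gamma c_i}$, the Hessian of the left side is
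congruent to $\Cov(X)-\Gamma\Diag(\E X)$ under the tilted law. The left side
is thus concave on a box and lies below its tangent plane at $s=\one$. For
the second claim, use \eqref{eq:DV} with $c_i=\Gamma^{-1}\log y_i$ on the
indicated coordinates and $c_i=0$ elsewhere.
\end{proof}

\subsection{Monomer influences}

From now on a \emph{model} is a simple graph with edge activities
$\lambda_e>0$, and $\mu(M)=\lambda^M/Z$ with $\lambda^M=\prod_{e\in M}\lambda_e$.
It is \emph{$\lambda$-bounded} if all $\lambda_e\le\lambda$. Nonedges have
activity zero. Unmatched vertices are called \emph{free}. Let $J_v$ indicate
that $v$ is free and $X_e$ that $e\in M$, and put $p_v=\E_\mu J_v$ and
$q_e=\E_\mu X_e$. A second law $\nu$ on matchings always has full support,
and we write
\[
 x_v=\E_\nu J_v/p_v,\qquad y_e=\E_\nu X_e/q_e .
\]
A superscript $U\subseteq V$ refers to the model on $G-U$, with $p_v^U=0$ for
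$v\in U$. Then
\begin{equation}\label{eq:basic}
 q_{uv}=\lambda_{uv}p_up_v^u,\qquad p_u+\sum_vq_{uv}=1,\qquad
 \frac1{p_u}=1+\sum_v\lambda_{uv}p_v^u .
\end{equation}
Parts (a)--(c) below are known; see \cite{AASV21,CCZ26,MY26}.

\begin{lemma}[Monomer influences]\label{lem:monomer}
Every model has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_{v\in V}|p_v^u-p_v|\le1$ for each $u$.
\item $\Var(\sum_vc_vJ_v)\le2\sum_vp_vc_v^2$.
\item $\log\E\exp(\sum_vc_vJ_v)\le\frac12\sum_vp_v(\ee^{2c_v}-1)$, and
$\sum_vp_v\phi(x_v)\le2\KL(\nu\|\mu)$.
\item If the model is $\lambda$-bounded and $w\notin U$, then
$|1/p_w^U-1/p_w|\le\lambda|U|$. In particular,
$\lambda_{uv}p_up_v\le(1+\lambda)q_{uv}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditioning on the partner of $u$ gives
$p_v-p_v^u=p_u\one_{\{v=u\}}+\sum_zq_{uz}(p_v^{uz}-p_v^u)$. Induction on the
number of vertices proves (a). Since
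$\Cov(J_u,J_v)=p_u(p_v^u-p_v)+p_u\one_{\{u=v\}}$, row $u$ of the covariance
matrix has absolute sum at most $2p_u$. This gives (b). Tilting by
$\exp(\sum c_vJ_v)$ gives the model with activities
$\lambda_{uv}\ee^{-c_u-c_v}$, so Lemma~\ref{lem:tilt} yields (c). Finally,
$|1/p_w^u-1/p_w|\le\lambda\sum_z|p_z^{wu}-p_z^w|\le\lambda$ by
\eqref{eq:basic} and (a). Deleting the vertices of $U$ one at a time proves (d).
\end{proof}

\subsection{The revealing process}\label{sec:reveal}

Let $\mu$ and $\nu=f\mu$, with $f>0$, be laws on a finite space, and let $X$
be a random subset of a finite index set, defined on this space. Give the
indices independent uniform times in $[0,1]$. Let $S_t$ consist of the
elements of $X$ whose time is at most $t$, and let $\mu_t,\nu_t$ be the
posteriors given $S_t$. Define
\[
 \alpha_t(S)=\E_\mu\bigl[\one_{\{S\subseteq X\}}(1-t)^{|X\setminus S|}\bigr],\qquad
 r_i=\frac{\alpha_t(S+i)}{\alpha_t(S)},\qquad
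 r_{ij}=\frac{\alpha_t(S+i+j)}{\alpha_t(S)} .
\]
These ratios are set to zero if an index is repeated or already belongs to
$S$. Thus $(1-t)r_i$ and $(1-t)^2r_{ij}$ are the posterior probabilities that
the indices belong to $X\setminus S$. Tildes denote the same quantities for
$\nu$. Put $x_i=\tilde r_i/r_i$ and $x_{ij}=\tilde r_{ij}/r_{ij}$. Sums run
over indices with $r_i>0$, and a term with a factor $r_{ij}=0$ is zero. We
write $\tE$ for expectation over $S=S_t$ when the underlying sample has law
$\nu$. For convex $\Phi$, let
$\br_\Phi(y,x)=\Phi(y)-\Phi(x)-\Phi'(x)(y-x)\ge0$.

\begin{lemma}[Evolution identities]\label{lem:evolution}
Let $H(t)=\tE\KL(\nu_t\|\mu_t)$. Let $\Phi$ and $\Psi$ be convex and $C^1$ on
$(0,\infty)$ and $[0,\infty)$, respectively, and put
$\chi(x)=x\Phi'(x)-\Phi(x)$. For $0<t<1$,
\begin{align}
 -H'(t)&=\tE\sum_ir_i\phi(x_i),\label{eq:first}\\
 \frac d{dt}\tE\sum_ir_i\Phi(x_i)
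 &=\tE\sum_{i,j}\Bigl[r_{ij}x_j\,\br_\Phi\Bigl(\frac{x_{ij}}{x_j},x_i\Bigr)
      -(r_{ij}-r_ir_j)\chi(x_i)(x_j-1)\Bigr],\label{eq:second}\\
 \frac d{dt}\tE\,\Psi(\tilde r_i)
 &\ge\tE\bigl[\tilde r_i\,\br_\Psi(0,\tilde r_i)\bigr]
 \qquad\text{for each }i.\label{eq:jump}
\end{align}
\end{lemma}
\begin{proof}
Under $\nu$ we have $\Prb(S_t=S)=t^{|S|}\tilde\alpha_t(S)$, and
$\partial_t\tilde\alpha_t(S)=-\sum_{j\notin S}\tilde\alpha_t(S+j)$. It follows that
\[
 \frac d{dt}\tE F(t,S_t)=\tE\,\mathcal AF,\qquad
 \mathcal AF=\partial_tF+\sum_j\tilde r_j\,[F(t,S+j)-F(t,S)] .
\]
The chain rule gives $H(t)=\KL(\nu\|\mu)-\tE\log(\tilde\alpha_t/\alpha_t)$.
Moreover,
$\mathcal A\log(\tilde\alpha_t/\alpha_t)=\sum_j(r_j-\tilde r_j+\tilde r_j\log x_j)$.
This proves \eqref{eq:first}.

Next, $\partial_tr_i=-\sum_j(r_{ij}-r_ir_j)$, and revealing $j$ changes $r_i$
to $r_{ij}/r_j$. The same holds with tildes. Hence
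\[
 \mathcal A\tilde r_i=0,\qquad \mathcal Ar_i=\sum_j(r_{ij}-r_ir_j)(x_j-1).
\]
The function $(\tilde r,r)\mapsto r\Phi(\tilde r/r)$ equals its tangent plane
$\Phi'(x_i)\tilde r-\chi(x_i)r$ at the current point plus
$r\,\br_\Phi(\tilde r/r,x_i)$. The tangent plane contributes
$-\chi(x_i)\mathcal Ar_i$. The remainder contributes only through jumps, and
gives the first term of \eqref{eq:second}. In the same way,
$\mathcal A\Psi(\tilde r_i)=\sum_j\tilde r_j\br_\Psi(\tilde r_{ij}/\tilde r_j,\tilde r_i)$.
Keeping only $j=i$ gives \eqref{eq:jump}.
\end{proof}

For matchings, $X$ will be either the edge set $M$ or the set of free
vertices. Suppose edges are revealed up to time $s$ and, independently, free
vertices up to time $t$. The posterior $\mu_{s,t}$ is the model with
activities $\lambda_e(1-s)/(1-t)^2$ on the graph left after deleting the
revealed vertices and the endpoints of the revealed edges. The observation
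has likelihood ratio $\E_{\mu_{s,t}}f$, and each edge of $M$ remains hidden
with probability $1-s$. Therefore the Dirichlet forms of the posteriors satisfy
\begin{equation}\label{eq:average}
 \tE\left[\frac{\cE_{\mu_{s,t}}(g,h)}{\E_{\mu_{s,t}}f}\right]=(1-s)\,\cE(g,h).
\end{equation}

\section{Modified log--Sobolev inequalities from pair correlations}

The term $a\|\delta\|_2^2$ in Theorem~\ref{thm:criterion} is harmless as long
as the rates $\tilde r_i$ are bounded. A large rate drops to zero when its
index is revealed, and \eqref{eq:jump} charges this drop to the Dirichlet form.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Normalize $\E_\mu f=1$ and reveal the sampled set itself. Put
$D(t)=\tE\sum_ir_i\phi(x_i)$ and $D^*(t)=\max_{[t,1]}D$. Since
$\alpha_1(S)=\mu(S)>0$ on $\Omega$, all quantities are continuous on $[0,1]$.
At $t=1$ we have $r_i=\mu(S+i)/\mu(S)$ and $x_i=f(S+i)/f(S)$. By
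\eqref{eq:phi} and \eqref{eq:first},
\begin{equation}\label{eq:endpoint}
 D(1)\le\cE(f,\log f),\qquad H(t)=\int_t^1D(s)\,ds\le(1-t)D^*(t).
\end{equation}
Apply \eqref{eq:second} with $\Phi=\phi$, so that $\chi(x)=x-1$, and discard
its first term. The sum that remains is
$-(1-t)^{-2}\delta^{\mathsf T}W_\pi\delta$, where $\pi=\mu_t^S$ and
$\delta_i=(1-t)(\tilde r_i-r_i)$. Assumption (ii) gives
\begin{equation}\label{eq:Dprime}
 -D'(t)\le a\,\tE\sum_i(\tilde r_i-r_i)^2+\frac{\beta(t)}{1-t}D^*(t).
\end{equation}

Assumption (i) implies $r_i\le\kappa$ at all times. Considering separately
$\tilde r_i\le2\kappa$ and $\tilde r_i>2\kappa$, and using \eqref{eq:phi} in
the first case, we get
\begin{equation}\label{eq:split}
 (\tilde r_i-r_i)^2\le4\kappa r_i\phi(x_i)+2\tilde r_i(\tilde r_i-\kappa)_+ .
\end{equation}
Let $\Psi(z)=\kappa\phi(z/\kappa)\one_{\{z>\kappa\}}$. Then
$\br_\Psi(0,z)=(z-\kappa)_+$. Also $0\le\Psi(\tilde r_i)\le r_i\phi(x_i)$,
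because $r\mapsto r\phi(z/r)$ decreases on $(0,z]$. Integrating
\eqref{eq:jump} yields
\[
 \int_0^1\tE\sum_i\tilde r_i(\tilde r_i-\kappa)_+\,dt\le D(1).
\]
Together with \eqref{eq:Dprime} and \eqref{eq:split}, this shows
\[
 D^*(t)\le(1+2a)D(1)+\int_t^1\Bigl(4a\kappa+\frac{\beta(s)}{1-s}\Bigr)D^*(s)\,ds .
\]
Gr\"onwall's inequality gives $D^*(0)\le(1+2a)\ee^{4a\kappa+I}D(1)$. Since
$\Ent_\mu f=H(0)$, the theorem follows from \eqref{eq:endpoint}.
\end{proof}

\section{Optimal mixing for matchings}

Put $\lambda_0=1/30$. We deduce Theorem~\ref{thm:optimal} from two estimates,
proved in Sections~\ref{sec:EI} and~\ref{sec:pair}.

\begin{proposition}[Entropic independence]\label{prop:EI}
In a $\lambda$-bounded model,
$\sum_eq_e\phi(y_e)\lesssim(1+\lambda)\KL(\nu\|\mu)$ for every $\nu$.
\end{proposition}

\begin{proposition}[Pair correlations]\label{prop:pair}
In a $\lambda$-bounded model with $\lambda\le\lambda_0$, for every $\nu$, the
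vector $\delta_e=q_e(y_e-1)$ satisfies
\[
 \delta^{\mathsf T}W_\mu\delta\le\|\delta\|_2^2+O(\sqrt\lambda)\KL(\nu\|\mu).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Consider a $\lambda$-bounded model. Each $\mu_t^S$ is a
$\lambda(1-t)$-bounded model. If $\lambda\le\lambda_0$,
Proposition~\ref{prop:pair} verifies Theorem~\ref{thm:criterion} with
$\kappa=\lambda_0$, $a=1$, and $\beta(t)=O(\sqrt{1-t})$. Thus
\eqref{eq:mlsi} holds with an absolute constant.

If $\lambda>\lambda_0$, normalize $\E_\mu f=1$ and reveal edges until time
$t_0=1-\lambda_0/\lambda$. By \eqref{eq:first} and Proposition~\ref{prop:EI},
\[
 -H'(t)\lesssim\Bigl(\frac1{1-t}+\lambda\Bigr)H(t),
 \qquad\text{so}\qquad H(0)\le\ee^{O(1+\lambda)}H(t_0).
\]
The posteriors at time $t_0$ are $\lambda_0$-bounded. The first case and
\eqref{eq:average} give $H(t_0)\lesssim\cE(f,\log f)$. This proves
\eqref{eq:mlsi}, and Lemma~\ref{lem:mixing} gives the mixing time.
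\end{proof}

\subsection{Third-order monomer interactions}\label{sec:third}

In this subsection the model is $\lambda$-bounded with $\lambda\le\lambda_0$.
For vertex sets $U,U'$, define
\[
 R(U,U')=\frac{Z^{U\cup U'}Z}{Z^UZ^{U'}}\one_{\{U\cap U'=\varnothing\}},\qquad
 W(U,U')=R(U,U')-1 .
\]
We regard vertices and edges as sets of size one and two. Then
$R(U,w)=p_w^U/p_w$, and $W(e,e')$ is the pair-correlation matrix $W_\mu$.
For $w\notin U$, Lemma~\ref{lem:monomer}(d) and \eqref{eq:basic} give
\begin{equation}\label{eq:recursion}
 \Bigl|\frac1{R(U,w)}-1\Bigr|\le|U|\lambda p_w,\qquad
 \frac1{R(U,w)}=p_w+\sum_zq_{wz}R^w(U,z).
\end{equation}
The first bound, symmetry, and Lemma~\ref{lem:monomer}(a) imply
\begin{equation}\label{eq:Wsmall}
 |W(u,w)|\le2\lambda\min\{p_u,p_w\}\quad(u\ne w),\qquad
 N_w:=\sum_{u\ne w}W(u,w)^2\le2\lambda .
\end{equation}
For an edge $e=uv$ we use two forms of the third-order interaction:
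\[
 T(e,w)=W(e,w)-W(u,w)-W(v,w),\qquad K(e,w)=R(e,w)-R(u,w)R(v,w).
\]
They are related by $T(e,w)=K(e,w)+W(u,w)W(v,w)$. A \emph{fractional
matching} is a vector $\omega\ge0$ on the edges with
$\sum_{e\ni v}\omega_e\le1$ for all $v$.

\begin{lemma}[Third-order interactions]\label{lem:third}
For every fractional matching $\omega$ and every vertex $w$,
\[
 \Theta_w:=\sum_{e\not\ni w}\omega_e|K(e,w)|\le7\lambda,\qquad
 \sum_e\omega_e|T(e,w)|\le7\lambda .
\]
\end{lemma}

The recursion \eqref{eq:recursion} follows the self-avoiding walk of
Godsil~\cite{God81}, which stops at $w$ only with probability $p_w$. An error
of order $\lambda$ at each step would therefore be too large. The proof shows
that the main error telescopes against $N_w$.

\begin{proof}
We prove by induction on the number of vertices that
\begin{equation}\label{eq:potential}
 \Xi_w:=\Theta_w+\tfrac12N_w+4\lambda p_w\le7\lambda .
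\end{equation}
This implies both claims. Indeed, edges avoiding $w$ contribute at most
$\Theta_w+N_w/2$ to the second sum, and $|T(wv,w)|=|W(v,w)|\le2\lambda p_w$.

\smallskip\noindent\emph{One step of the recursion.}
Let $z$ be the partner of $w$ in a sample from $\mu$, with $z=\dagger$ if $w$
is free. Set $R^w(U,\dagger)=1$ and
$p^w_\dagger=N^w_\dagger=\Theta^w_\dagger=\Xi^w_\dagger=0$. For $U\not\ni w$, let
$A_U=R^w(U,z)$, so that $1/R(U,w)=\E A_U$. For $e=uv$ avoiding $w$,
\[
 K(e,w)=-R(e,w)R(u,w)R(v,w)\bigl(\E[A_e-A_uA_v]+\Cov(A_u,A_v)\bigr).
\]
By \eqref{eq:recursion}, the product of the three ratios is at most
$(1-4\lambda p_w)^{-1}$. The variable $A_e-A_uA_v$ is zero for
$z\in\{u,v,\dagger\}$ and equals $K^w(e,z)$ otherwise. Hence
\begin{equation}\label{eq:step}
 (1-4\lambda p_w)\Theta_w\le\E\Theta_z^w
 +\sum_{uv\not\ni w}\omega_{uv}|\Cov(A_u,A_v)| .
\end{equation}

\smallskip\noindent\emph{The covariance term.}
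Write $A_u=1+a_u-\one_{\{z=u\}}$, where $a_u=W^w(u,z)\one_{\{z\ne u\}}$. Then
$|a_u|\le2\lambda p_z^w$ and $\sum_{u\ne w}a_u^2=N_z^w$. Expanding,
\[
 \Cov(A_u,A_v)=\Cov(a_u,a_v)-\Cov(\one_{\{z=u\}},a_v)
 -\Cov(\one_{\{z=v\}},a_u)-q_{wu}q_{wv}.
\]
We sum the absolute values against $\omega$. Since
$|\Cov(\one_{\{z=u\}},a_v)|\le2\lambda q_{wu}(p_u^w+\E p_z^w)$, the two middle
terms together contribute at most $4\lambda\E p_z^w$. The last term contributes
at most $\frac12\sum_uq_{wu}^2\le\frac12\lambda p_w$. The first contributes
at most
\[
 \frac12\sum_{u\ne w}\Var a_u=\frac12\E N_z^w-\frac12\sum_{u\ne w}(\E a_u)^2 .
\]
Now $\E a_u=b_u+q_{wu}$ with $b_u=1/R(u,w)-1$. By \eqref{eq:recursion},
$(1-\lambda p_w)|W(u,w)|\le|b_u|\le\lambda p_w$. Therefore, using $2N_w\le1$,
\[
 \sum_{u\ne w}(\E a_u)^2\ge(1-2\lambda p_w)N_w-2\lambda p_w\ge N_w-3\lambda p_w .
\]

\smallskip\noindent\emph{Closing the induction.}
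Substitution in \eqref{eq:step} gives
$(1-4\lambda p_w)\Theta_w+\frac12N_w\le\E\Xi_z^w+2\lambda p_w$. The induction
hypothesis in $G-w$ gives $\E\Xi_z^w\le7\lambda(1-p_w)$; this is trivial when
$w$ is isolated. Thus
\[
 (1-4\lambda p_w)\Xi_w\le7\lambda(1-p_w)+6\lambda p_w=7\lambda(1-p_w/7).
\]
As $4\lambda\le1/7$, this proves \eqref{eq:potential}.
\end{proof}

\begin{corollary}[Negative definiteness]\label{cor:negative}
The matrix $W_V=(W(u,v))_{u,v\in V}$ is negative definite.
\end{corollary}
\begin{proof}
For all $v,w$,
\[
 p_vW(v,w)+\sum_{e\ni v}q_eW(e,w)=-\one_{\{v=w\}} .
\]
For $v\ne w$, this is the difference between the identities
$p_v+\sum_{e\ni v}q_e=1$ in $G-w$ and in $G$. For $v=w$, every $W$ on the left is $-1$.
Let $\mathsf L=\Diag(p)+\sum_eq_e\one_e\one_e^{\mathsf T}\succ0$, where
$\one_e$ indicates the endpoints of $e$. The identity becomes
\[
 -\mathsf LW_V=\mathrm{Id}+\mathsf E,\qquad
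 \mathsf E(v,w)=\sum_{e\ni v}q_eT(e,w).
\]
By Lemma~\ref{lem:third} with $\omega=q$, the columns of $\mathsf E$ have
absolute sums at most $14\lambda<1$. All eigenvalues of $-\mathsf LW_V$
therefore have positive real part. This matrix is similar to the symmetric
matrix $-\mathsf L^{1/2}W_V\mathsf L^{1/2}$, so $W_V\prec0$.
\end{proof}

\subsection{Entropic independence at every activity}\label{sec:EI}

Moderate ratios $y_e$ are controlled by covariance, and large ratios by a
product bound.

\begin{lemma}[Edge covariance; cf.\ \cite{CCZ26}]\label{lem:cov}
In a $\lambda$-bounded model, $\Cov(X)\preceq(2+20\lambda)\Diag(q)$.
\end{lemma}

The proof is in Appendix~\ref{app:cov}.

\begin{lemma}[Product bound]\label{lem:product}
For each $\lambda>0$ there is $Y\ge1$ with $Y\lesssim(1+\lambda)^3$ such that
every $\lambda$-bounded model satisfies $\mu(S\subseteq M)\le\prod_{e\in S}Yq_e$
for all $S\subseteq E$.
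\end{lemma}
\begin{proof}
Suppose first that $\lambda\le\lambda_0$. For $c\ge0$, the Hessian of
$\log\E\prod_v(1+c_vJ_v)$ is diagonally congruent to the matrix $W_V$ of the
model with activities $\lambda_{uv}/((1+c_u)(1+c_v))$. By
Corollary~\ref{cor:negative} the function is concave, so it is at most
$\sum_vp_vc_v$. The choice $c_v=\one_{\{v\in U\}}/p_v$ gives
\begin{equation}\label{eq:freeproduct}
 \mu(\text{all of $U$ is free})\le\prod_{v\in U}\ee\,p_v .
\end{equation}

For general $\lambda$, multiply all activities by a scalar $\theta$. Since
$2|M|=|V|-\sum_uJ_u$, Lemma~\ref{lem:monomer}(a) gives
\[
 \frac{d\log p_v}{d\log\theta}=\E\bigl[|M|\bigm|J_v=1\bigr]-\E|M|
 =-\frac12\Bigl(1+\sum_u(p_u^v-p_u)\Bigr)\in[-1,0].
\]
Take $\theta=\min\{1,\lambda_0/\lambda\}$. Scaling by $\theta$ multiplies each
monomer probability by a factor in $[1,1/\theta]$. The left side of
\eqref{eq:freeproduct} is a product of monomer probabilities in induced
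subgraphs, so it does not decrease. Hence \eqref{eq:freeproduct} holds in the
original model with $\ee/\theta$ in place of $\ee$. For a matching $S$, the
probability $\mu(S\subseteq M)$ is $\lambda^S$ times the probability that all
endpoints of $S$ are free. Lemma~\ref{lem:monomer}(d) now gives the claim
with $Y=(\ee/\theta)^2(1+\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:EI}]
Choose $\Gamma\lesssim1+\lambda$ with $\Gamma\ge2+20\ee\lambda$ and
$\ee^\Gamma\ge(\ee Y)^2$. Let $F=\{e:y_e>\ee^\Gamma\}$. Lemmas~\ref{lem:cov}
and~\ref{lem:tilt}, with $b=1$, give
$\sum_{e\notin F}q_e\phi(y_e)\le\Gamma\KL(\nu\|\mu)$.

For $e\in F$, put $c_e=\log(y_e/Y)\ge0$. Expand
$\prod_{e\in F}(1+(\ee^{c_e}-1)X_e)$ and apply Lemma~\ref{lem:product}. This
gives $\log\E_\mu\exp(\sum_Fc_eX_e)\le\sum_Fq_ey_e$. By \eqref{eq:DV},
\[
 \KL(\nu\|\mu)\ge\sum_{e\in F}q_ey_e\log\frac{y_e}{\ee Y}
 \ge\frac12\sum_{e\in F}q_ey_e\log y_e\ge\frac12\sum_{e\in F}q_e\phi(y_e).\qedhere
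\]
\end{proof}

\subsection{The pair-correlation bound}\label{sec:pair}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
We use the notation of Section~\ref{sec:third}. Define the symmetric remainder
\[
 F(e,e')=W(e,e')-\one_{\{e=e'\}}-\sum_{u\in e,\,w\in e'}W(u,w)
 -\sum_{w\in e'}T(e,w)-\sum_{u\in e}T(e',u).
\]
With $\eta_w=\sum_{e\ni w}\delta_e=p_w(1-x_w)$, we have
\begin{equation}\label{eq:decomp}
 \delta^{\mathsf T}W_\mu\delta=\|\delta\|_2^2+\eta^{\mathsf T}W_V\eta
 +2\sum_{e,w}\delta_eT(e,w)\eta_w+\delta^{\mathsf T}F\delta .
\end{equation}
The second term is nonpositive by Corollary~\ref{cor:negative}. Put
$\sigma_e=q_e(1+y_e)$, so that $\sigma/2$ is a fractional matching, and let
\[
 h_E=\sum_e\frac{\delta_e^2}{\sigma_e},\qquad
 h_V=\sum_w\frac{\eta_w^2}{p_w(1+x_w)} .
\]
By \eqref{eq:phi}, Lemma~\ref{lem:monomer}(c), and Proposition~\ref{prop:EI},
$h_E+h_V\lesssim\KL(\nu\|\mu)$. It suffices to bound the last two terms of
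\eqref{eq:decomp} by $O(\sqrt\lambda)(h_E+h_V)$.

\smallskip\noindent\emph{The mixed term.}
Lemmas~\ref{lem:third} and~\ref{lem:monomer}(a) give
\[
 \sum_e\sigma_e|T(e,w)|\le14\lambda,\qquad
 \sum_wp_w|T(uv,w)|=\sum_w|p_w^{uv}-p_w^u-p_w^v+p_w|\le2 .
\]
Since $|\delta_e|\le\sigma_e$, the vertices with $x_w>2$ contribute at most
$14\lambda\sum_{x_w>2}|\eta_w|\le42\lambda h_V$ to
$\sum_{e,w}|\delta_eT(e,w)\eta_w|$. By Cauchy--Schwarz, the other vertices
contribute at most
\[
 \Bigl(\sum_{e,w}\frac{\delta_e^2}{\sigma_e}p_w|T(e,w)|\Bigr)^{1/2}
 \Bigl(\sum_{e,\,w:x_w\le2}\frac{\eta_w^2}{p_w}\sigma_e|T(e,w)|\Bigr)^{1/2}
 \le\sqrt{2h_E\cdot42\lambda h_V}.
\]

\smallskip\noindent\emph{The remainder.}
We claim that $\sum_{e'}\sigma_{e'}|F(e,e')|\lesssim\lambda$ for every $e=uv$.
This gives $|\delta^{\mathsf T}F\delta|\lesssim\lambda h_E$, because
$2|\delta_e\delta_{e'}|\le\delta_e^2\sigma_{e'}/\sigma_e+\delta_{e'}^2\sigma_e/\sigma_{e'}$.
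Lemma~\ref{lem:third} handles $T(e',u)$ and $T(e',v)$. For $e'=wz$, what is
left of $F(e,e')$ is
\[
 F_0(e,e')=W(e,e')-\one_{\{e=e'\}}-W(e,w)-W(e,z).
\]
This is zero for $e'=e$. If $w\in e$ and $z\notin e$, it is $-W(e,z)=O(\lambda)$,
and such edges have total $\sigma$-weight at most four. If $e'$ is disjoint
from $e$, use the identity $R(e,U)=R(U,u)R^u(U,v)$ for $U=e',\{w\},\{z\}$ to get
\[
 F_0(e,e')=K(e',u)R^u(e',v)+R(w,u)R(z,u)K^u(e',v)+W(e,w)W(e,z).
\]
All ratios here are at most two. By Lemma~\ref{lem:third} in $G$ and in $G-u$,
the first two terms have $\sigma$-weighted absolute sum $O(\lambda)$. The
third has weighted absolute sum at most $\sum_{w\notin e}W(e,w)^2$. This is
$O(\lambda)$ by \eqref{eq:Wsmall}, since $W(e,w)=W(w,u)R^u(w,v)+W^u(w,v)$.
\end{proof}

\section{Near-linear mixing at large activity}\label{sec:poly}

This section proves Theorem~\ref{thm:poly} and uses only the preliminaries.
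Fix $\Lambda\ge1$ and $n\ge2$, and put $L=\log(4\Lambda n)$. Consider a
$\Lambda$-bounded model on at most $n$ vertices and a law $\nu=g^2\mu$ with
$g>0$. Define
\[
 \mathsf H_V=\sum_vp_v(\sqrt{x_v}-1)^2,\qquad
 \mathsf H_E=\sum_eq_e(\sqrt{y_e}-1)^2 .
\]
The main estimate concerns monomers.

\begin{proposition}[Monomer marginals]\label{prop:monomer}
$\mathsf H_V\lesssim\Lambda^2\log^3n\;\cE(g,g)$.
\end{proposition}

We first deduce the theorem. The proposition is proved in
Sections~\ref{sec:maximal} and~\ref{sec:reroute}.

\subsection{From monomers to the log--Sobolev inequality}

Let $\Phi$ equal $\phi$ on $(0,4]$ and its tangent line at $4$ on $[4,\infty)$.
Then $0\le\Phi(x)\lesssim(\sqrt x-1)^2$ and $\chi(x)=\min\{x,4\}-1$. From
\eqref{eq:phi} and $\Phi''(x)=\one_{\{x<4\}}/x$ we obtain
\begin{equation}\label{eq:bregman}
 \br_\Phi(x',x)\gtrsim(\sqrt{x'}-\sqrt x)^2\ \text{ if }x\le2,\qquad
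 \br_\Phi(x',x)\gtrsim1\ \text{ if }x>2\text{ and }x'<\tfrac32 .
\end{equation}
For $u\ne v$, let $x_{uv}=\E_\nu[J_uJ_v]/\E_\mu[J_uJ_v]$. The quantity
\[
 \mathsf Q=\sum_{u\ne v}\E_\mu[J_uJ_v]\,x_u\,\br_\Phi(x_{uv}/x_u,x_v)
\]
measures how far $x_{uv}$ is from $x_ux_v$.

\begin{lemma}[Edge marginals]\label{lem:edge}
$\mathsf H_E\lesssim L\,(\cE(g,g)+\Lambda\mathsf Q)$.
\end{lemma}
\begin{proof}
Label each edge $e=uv$ so that $x_u\ge x_v$, and put
\[
 \xi_e=(\sqrt{y_e}-\sqrt{x_{uv}})^2+x_u\br_\Phi(x_{uv}/x_u,x_v).
\]
For a random matching $O$ of $G-u-v$, we have $\sqrt{y_e}=\|g(O+e)\|_2$ and
$\sqrt{x_{uv}}=\|g(O)\|_2$. The triangle inequality and
$q_e\le\Lambda\E_\mu[J_uJ_v]$ give $\sum_eq_e\xi_e\le\cE(g,g)+\Lambda\mathsf Q$.

We have $x_v\le1/p_v\le\Lambda n$. Let
$\theta_v=\log\max\{x_v,1/(4\Lambda n)\}$ and $\theta_e=\theta_u+\theta_v$, so
$|\theta_e|\le2L$. Since $\sum_{e\ni v}q_e(y_e-1)=-p_v(x_v-1)$,
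\begin{equation}\label{eq:sign}
 \sum_eq_e(y_e-1)\theta_e=-\sum_vp_v(x_v-1)\theta_v\le0 .
\end{equation}
We show that each edge satisfies one of
\begin{equation}\label{eq:dichotomy}
 (\sqrt{y_e}-1)^2\lesssim(y_e-1)\theta_e,\qquad\qquad
 (\sqrt{y_e}-1)^2+|(y_e-1)\theta_e|\lesssim L\xi_e .
\end{equation}
Summing with weights $q_e$ and using \eqref{eq:sign} then proves the lemma.

Suppose $x_v>2$. If $y_e\ge2$, the first alternative holds. If $y_e<2$, then
either $x_{uv}\ge3$ or $x_{uv}/x_u<3/2$. In both cases $\xi_e\gtrsim1$, and
the second alternative holds.

Suppose $x_v\le2$. Put $a=\sqrt{y_e}-1$ and $b=\sqrt{x_ux_v}-1$. By
\eqref{eq:bregman}, $(a-b)^2\lesssim\xi_e$. Either $\theta_e=2\log(1+b)$, or
$x_v<1/(4\Lambda n)$, in which case $b\le-1/2$ and $\theta_e\le-\log4$. Thus
$\theta_e$ has the sign of $b$, and
\[
 \min\{|b|,1\}\le|\theta_e|\lesssim L\min\{|b|,1\}.
\]
Recall that $y_e-1=a(a+2)$ and $a\ge-1$. If $|a-b|\le|a|/2$, the first
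alternative follows. Otherwise $|a|+|b|\lesssim|a-b|$, and
$|(y_e-1)\theta_e|\lesssim L(a^2+|ab|)$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
It suffices to prove \eqref{eq:lsi} for $g>0$ with $\E_\mu g^2=1$. Reveal
edges up to time $s<1$ and free vertices up to time $t\le1/2$. The posteriors
are $\Lambda$-bounded with $\Lambda=4\lambda$. Write $\mathsf H_V(s,t)$,
$\mathsf H_E(s,t)$, $\mathsf Q(s,t)$, and $H(s,t)$ for the $\tE$-averages of
$\mathsf H_V$, $\mathsf H_E$, $\mathsf Q$, and the relative entropy of the
posterior pair. Put $A=\Lambda^2\log^3n\;\cE(g,g)$. By
Proposition~\ref{prop:monomer} and \eqref{eq:average},
\begin{equation}\label{eq:HV}
 \mathsf H_V(s,t)\lesssim(1-s)A .
\end{equation}

Fix $s$, condition on the revealed edges, and apply \eqref{eq:second} to the
free vertices. Its first term sums to $(1-t)^{-2}\mathsf Q$. In its second
term, $r_{uv}-r_ur_v=(1-t)^{-2}p_u(p_v^u-p_v)$ is symmetric, and
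\[
 |\chi(x_v)(x_u-1)|\lesssim(\sqrt{x_u}-1)^2+(\sqrt{x_v}-1)^2 .
\]
For $x_u>4$ this uses $|\chi|\le3$, and for $x_u\le4$ it uses
$|\chi(x)|\le3|\sqrt x-1|$. By Lemma~\ref{lem:monomer}(a), the second term
therefore sums to $O(\mathsf H_V)$. The differentiated quantity lies between
$0$ and $O(\mathsf H_V(s,t))$. Integrating and using \eqref{eq:HV} gives
$\int_0^{1/2}\mathsf Q(s,t)\,dt\lesssim(1-s)A$. Lemma~\ref{lem:edge} and
\eqref{eq:average} now yield
\begin{equation}\label{eq:HE}
 \int_0^{1/2}\mathsf H_E(s,t)\,dt\lesssim(1-s)L\Lambda A .
\end{equation}

In each posterior, $x_v\le\Lambda n$ and
$y_e\le1/q_e\le(\Lambda n)^2/(1-s)$, where we used $\lambda\ge1$. Apply
\eqref{eq:first} and \eqref{eq:phi}, first to the free vertices and then to
the edges. For every $t\le1/2$,
\[
 H(0,0)\lesssim L\int_0^t\mathsf H_V(0,t')\,dt'
 +\int_0^1\Bigl(L+\log\frac1{1-s}\Bigr)\frac{\mathsf H_E(s,t)}{1-s}\,ds .
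\]
Average over $t$ and use \eqref{eq:HV} and \eqref{eq:HE}. We obtain
$\Ent_\mu(g^2)=H(0,0)\lesssim L^2\Lambda A$, which is \eqref{eq:lsi}.

A reversible kernel with nonnegative spectrum and log--Sobolev constant
$\alpha$ has mixing time
$O(\alpha^{-1}[\log\log(\ee^2/\mu_{\min})+\log(1/\varepsilon)])$, where
$\mu_{\min}$ is the least stationary probability
\cite[Corollary 3.8]{DSC96}. The Glauber kernel is an average of projections,
so this applies. Here $\alpha^{-1}\lesssim\lambda^4m\log^5(\lambda n)$ and
$\mu_{\min}\ge(1+\lambda)^{-m}$.
\end{proof}

\subsection{A maximal inequality along alternating paths}\label{sec:maximal}

\paragraph{Trajectories.}
Introduce a dummy symbol $\dagger$, with
$\lambda_{v\dagger}=p_\dagger=J_\dagger=1$. Edges at $\dagger$ are omitted from
matchings. A \emph{track} is a sequence
\[
 P=(u_0,v_0,u_1,v_1,\ldots,u_\ell,v_\ell,u_{\ell+1}),\qquad\ell\ge0,
\]
forming a simple path of $G$, except that each of $u_0$ and $u_{\ell+1}$ may
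be $\dagger$. A \emph{trajectory} is a triple $\tau=(P,N,N')$, where $N,N'$
are matchings of $G-V(P)$. Its \emph{mass} is
$\mathfrak m(\tau)=\lambda^P\lambda^N\lambda^{N'}/Z^2$, and $\int$ denotes
summation against $\mathfrak m$. Put $e_j^-=u_jv_j$ and $e_j^+=v_ju_{j+1}$ for
$0\le j\le\ell$, and define the matchings
\begin{align*}
 M_k&=N\cup\{e_j^+:j<k\}\cup\{e_j^-:j>k\}&&(-1\le k\le\ell+1),\\
 B_k&=N'\cup\{e_j^-:j\le k\}\cup\{e_j^+:j>k\}&&(-1\le k\le\ell).
\end{align*}
The sequence $(M_k)$ flips the track. It deletes $e_0^-$, then moves the free
vertex from $v_0$ to $v_\ell$, and finally inserts $e_\ell^+$. For
$1\le k\le\ell$, \emph{step $k$} changes the partner of $u_k$ from $v_k$ to
$v_{k-1}$. Reversing $P$ preserves mass and reverses the sequence $(M_k)$.
We use two other descriptions of trajectories.

\emph{Exploration.} Fix $A=M_{-1}$ and $v_0$. Then $u_0$ is the $A$-partner of
$v_0$, or $\dagger$. Trajectories with these data correspond bijectively to
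matchings $B=B_{-1}$ of $G-u_0$, and have mass $\mu(A)\mu(B)$. To recover the
track, let $u_{k+1}$ be the $B$-partner of $v_k$. Stop if it is $\dagger$ or
free in $A$; otherwise let $v_{k+1}$ be its $A$-partner. Let $\cF_k$ record the
first $k$ rounds. On the event $\{k\le\ell\}\in\cF_k$, the matching $M_k$ is
$\cF_k$-measurable, and the unexplored part of $B$ has the matching law on
\[
 G_k=G-\{u_0,v_0,\ldots,v_{k-1},u_k\}.
\]

\emph{Encoding.} For $0\le k\le\ell$, the tuple $(M_k,v_k,u_{k+1},B_k)$
determines $(\tau,k)$. Indeed, the two parts of the track are the components
of $v_k$ and $u_{k+1}$ in $M_k\oplus B_k$. The vertex $v_k$ is free in $M_k$,
the vertex $u_{k+1}$ is free in $B_k$, and
$\mathfrak m(\tau)=\mu(M_k)\lambda_{v_ku_{k+1}}\mu(B_k)$. So for every $F\ge0$,
\begin{equation}\label{eq:encoding}
 \int\sum_{k=0}^\ell F(M_k,v_k,u_{k+1},B_k)
 \le\sum_{(M,v)}\mu(M)\sum_{u\in V\cup\{\dagger\}}\lambda_{vu}\,
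 \E_{B\sim\mu}\bigl[J_u(B)F(M,v,u,B)\bigr].
\end{equation}
Here and below, $(M,v)$ ranges over matchings with a marked free vertex. In
particular, the final insertion satisfies
\begin{equation}\label{eq:ends}
 \int\bigl(g(M_{\ell+1})-g(M_\ell)\bigr)^2\le2\,\cE(g,g).
\end{equation}
By reversal, so does the initial deletion.

\begin{lemma}[Flipping coupling]\label{lem:flip}
$\mathsf H_V\le\int(g(M_{\ell+1})-g(M_{-1}))^2$.
\end{lemma}
\begin{proof}
Trajectories with $u_0=\dagger$ and $v_0=v$ correspond to pairs $(A,B)$ with
$v$ free in $A$, and have total mass $p_v$. Swapping $A$ and $B$ on the
component of $v$ in $A\oplus B$ is a mass-preserving bijection onto the pairs
with $v$ free in $B$. After normalization, $M_{-1}$ therefore has law
$\mu(\cdot\mid J_v=1)$ and $M_{\ell+1}$ has law $\mu$. The $L^2$ norms of
$g(M_{-1})$ and $g(M_{\ell+1})$ are $\sqrt{x_v}$ and $1$. Apply the triangle
inequality and sum over $v$.
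\end{proof}

\paragraph{Steps of bounded load.}
For a matching $O$, let $\ld_u(O)=p_u\sum_{v\in V}\lambda_{uv}J_v(O)$. The
\emph{load of step $k$} is $\ld_{u_k}(M_{k-1}\cap M_k)$. For $R>0$, let
$\Delta_k^R=g(M_k)-g(M_{k-1})$ if $1\le k\le\ell$ and this load is at most
$R$. Otherwise let $\Delta_k^R=0$. The next bound does not depend on the
length of the track.

\begin{lemma}[Maximal inequality]\label{lem:maximal}
\[
 \int\max_{i\le j}\Bigl(\sum_{k=i}^j\Delta_k^R\Bigr)^2\lesssim\Lambda R\;\cE(g,g).
\]
\end{lemma}
\begin{proof}
Fix $(M,v)$. If a neighbor $u$ of $v$ is matched to $v'$ in $M$, put
$O=M-uv'$ and
\[
 \gamma(M,v,u)=\bigl(g(O+uv)-g(O+uv')\bigr)\one_{\{\ld_u(O)\le R\}}.
\]
For all other $u\in V\cup\{\dagger\}$, put $\gamma(M,v,u)=0$. Bound the squared
difference by twice the squared differences from $g(O)$. This gives
\begin{equation}\label{eq:energy}
 \mathcal D:=\sum_{(M,v)}\mu(M)\sum_u\lambda_{vu}p_u\gamma(M,v,u)^2
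 \le4R\sum_{u,O,v}\mu(O+uv)\bigl(g(O+uv)-g(O)\bigr)^2=8R\,\cE(g,g),
\end{equation}
where $u,v$ are adjacent and free in $O$. Subtract a constant depending on
$(M,v)$ to obtain $\bar\gamma$ with
$\sum_{u\in V\cup\{\dagger\}}\lambda_{vu}p_u\bar\gamma(M,v,u)=0$. Replacing
$\gamma$ by $\bar\gamma$ does not increase $\mathcal D$. Write
$\bar\gamma_k(u)=\bar\gamma(M_k,v_k,u)$. By \eqref{eq:encoding},
\begin{equation}\label{eq:squares}
 \int\sum_k\bar\gamma_k(u_{k+1})^2\le\mathcal D,\qquad
 \int\sum_k(\Delta_k^R)^2\le\mathcal D .
\end{equation}

\smallskip\noindent\emph{Forward and backward sums.}
We have $\gamma(M_k,v_k,u_{k+1})=\Delta_{k+1}^R$ and
$\gamma(M_k,v_k,u_k)=-\Delta_k^R$. The centering constants cancel in their
difference, so for $1\le j\le\ell$,
\[
 2\sum_{k=1}^j\Delta_k^R=\Delta_j^R+\sum_{k=0}^{j-1}\bar\gamma_k(u_{k+1})
 -\sum_{k=0}^{j-1}\bar\gamma_k(u_k).
\]
Under reversal, the last sum becomes a difference of two sums of the
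preceding type. By \eqref{eq:energy} and \eqref{eq:squares}, it remains to prove
\begin{equation}\label{eq:forward}
 \int\max_{j\le\ell}\Bigl(\sum_{k=0}^j\bar\gamma_k(u_{k+1})\Bigr)^2
 \lesssim\Lambda\mathcal D .
\end{equation}
Use the exploration for each fixed $(A,v_0)$, setting all terms with $k>\ell$
to zero. Let $d_k=\E[\bar\gamma_k(u_{k+1})\mid\cF_k]$. The variables
$\bar\gamma_k(u_{k+1})-d_k$ are martingale differences. By Doob's inequality
and \eqref{eq:squares}, their maximal partial sum has integrated square at
most $4\mathcal D$.

\smallskip\noindent\emph{The drift.}
In $G_k$, the probability that $v_k$ is matched to $u$ is $\lambda_{v_ku}$
times the probability that both are free. Hence
\[
 d_k=\E\bigl[\one_{\{u_{k+1}=\dagger\}}\Sigma_k\bigm|\cF_k\bigr],\qquad
 \Sigma_k=\sum_{u\in V(G_k)\cup\{\dagger\}}\lambda_{v_ku}J_u(B)\bar\gamma_k(u).
\]
The event $u_{k+1}=\dagger$ can occur only for $k=\ell$. The dual form of
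Doob's inequality states that
$\|\sum_k\E[\zeta_k\mid\cF_k]\|_2\le2\|\sum_k\zeta_k\|_2$ for $\zeta_k\ge0$.
It gives
\begin{equation}\label{eq:drift}
 \int\Bigl(\sum_k|d_k|\Bigr)^2\le4\int\one_{\{u_{\ell+1}=\dagger\}}\Sigma_\ell^2 .
\end{equation}
Define the full sum
$\Sigma(M,v,B)=\sum_{u\in V\cup\{\dagger\}}\lambda_{vu}J_u(B)\bar\gamma(M,v,u)$.
When $u_{\ell+1}=\dagger$, the matching $B_\ell$ agrees with $B$ off the track
and covers every track vertex except possibly $v_0$. So $\Sigma_\ell$ and
$\Sigma(M_\ell,v_\ell,B_\ell)$ differ by at most one summand. For $B\sim\mu$,
the sum $\Sigma(M,v,B)$ has mean zero by the choice of centering. Thus
\eqref{eq:encoding} and Lemma~\ref{lem:monomer}(b) give
\begin{align*}
 \int\one_{\{u_{\ell+1}=\dagger\}}\Sigma_\ell^2
 &\le\sum_{(M,v)}\mu(M)\,\E_{B\sim\mu}\Bigl[2\Sigma(M,v,B)^2
   +2\sum_{u\in V}\lambda_{vu}^2J_u(B)\bar\gamma(M,v,u)^2\Bigr]\\
 &\le6\sum_{(M,v)}\mu(M)\sum_{u\in V}\lambda_{vu}^2p_u\bar\gamma(M,v,u)^2
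 \le6\Lambda\mathcal D .
\end{align*}
With \eqref{eq:drift}, this proves \eqref{eq:forward}.
\end{proof}

\subsection{Rerouting trajectories of large load}\label{sec:reroute}

Lemma~\ref{lem:maximal} costs a factor $R$ on steps of load $R$. A vertex of
that load also has many free neighbors. Matching it to a random one of them
spreads the flow enough to recover the factor.

\begin{proof}[Proof of Proposition~\ref{prop:monomer}]
We bound the integral in Lemma~\ref{lem:flip} separately on $O(\log n)$
classes of trajectories, each closed under reversal.

\smallskip\noindent\emph{Exceptional trajectories.}
Call $\tau$ \emph{exceptional} if
\[
 p_u\sum_{z\in V\setminus V(P)}\lambda_{uz}J_z(N')>3\Lambda\log n
 \quad\text{for some }u\in V.
\]
Then every $B_k$ lies in $\mathcal B=\{B:\max_u\ld_u(B)>3\Lambda\log n\}$.
The numbers $c_z=p_u\lambda_{uz}/\Lambda$ lie in $[0,1]$, and
$\sum_zp_zc_z\le2$ by Lemma~\ref{lem:monomer}(d). Part (c) of that lemma gives
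$\E_\mu\exp(\ld_u/\Lambda)\le\ee^7$, so $\mu(\mathcal B)\le\ee^7n^{-2}$. Apply
Cauchy--Schwarz to the at most $n$ steps, and then \eqref{eq:encoding}. The
calculation in \eqref{eq:energy}, now with
$\sum_{v\in V}\lambda_{uv}J_v(O)\le\Lambda n$, gives
\[
 \int_{\text{exceptional}}\bigl(g(M_\ell)-g(M_0)\bigr)^2
 \le n\,\mu(\mathcal B)\cdot8\Lambda n\,\cE(g,g)\lesssim\Lambda\,\cE(g,g).
\]
The two end moves are covered by \eqref{eq:ends}.

\smallskip\noindent\emph{The remaining classes.}
For a nonexceptional trajectory and $1\le k\le\ell$, put
\[
 \kappa_k=p_{u_k}\sum_{z\in V\setminus V(P)}\lambda_{u_kz}J_z(N),\qquad
 \kappa_*=\max_k\kappa_k\le\Lambda n,
\]
with $\kappa_*=0$ if $\ell=0$. Step $k$ has load at most $\kappa_k+4\Lambda$.
Let $b=\lceil\log_2n\rceil$. By Lemma~\ref{lem:maximal} and \eqref{eq:ends},
trajectories with $\kappa_*\le\Lambda b$ contribute
$O(\Lambda^2\log n)\cE(g,g)$. The others fall into $O(\log n)$ classes
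\[
 \mathcal C_R=\{\tau\text{ nonexceptional}:R<\kappa_*\le2R\},\qquad
 R=2^j\Lambda b,\quad j\ge0 .
\]
We show that each class contributes $O(\Lambda^2\log^2n)\cE(g,g)$.

Given $\tau\in\mathcal C_R$, choose a step $s$ with probability proportional
to $\kappa_s^b\one_{\{\kappa_s>R/2\}}$. Since $n(R/2)^b\le\kappa_*^b$,
\begin{equation}\label{eq:choice}
 \Prb(s\mid\tau)\le\frac{2\kappa_s^b}{\sum_{k=1}^\ell\max\{\kappa_k,R/2\}^b}.
\end{equation}
Then choose a vertex $z\in V\setminus V(P)$, free in $N$, with probability
$p_{u_s}\lambda_{u_sz}/\kappa_s$. Put
\[
 M^*=N\cup\{u_sz\}\cup\{e_j^-:j<s\}\cup\{e_j^+:j\ge s\}.
\]
The law of $M^*$ is unchanged when $\tau$ is reversed. Therefore
\begin{equation}\label{eq:half}
 \int_{\mathcal C_R}\bigl(g(M_{\ell+1})-g(M_{-1})\bigr)^2
 \le4\int_{\mathcal C_R}\E\bigl(g(M^*)-g(M_{-1})\bigr)^2 .
\end{equation}

\smallskip\noindent\emph{A new trajectory through $M_{-1}$ and $M^*$.}
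Since $z$ is free in $N$, its component $C$ in $N\oplus N'$ is a path, possibly
trivial, with endpoint $z$. Let $\hat P$ follow $C$ towards $z$ and continue
with $u_s,v_s,\ldots,u_{\ell+1}$. If $C$ has an even number of edges, prepend
$\dagger$. Then $\hat P$ is a track in which $z=\hat v_{\hat s-1}$ and
$u_s=\hat u_{\hat s}$ for some $\hat s\ge1$. Define $\hat\tau=(\hat P,\hat N,\hat N')$ by
\[
 \hat N=(N\setminus C)\cup\{e_j^-:j<s\},\qquad
 \hat N'=(N'\setminus C)\cup\{e_j^+:j<s-1\}.
\]
This trajectory has four properties.
\begin{enumerate}[label=(\arabic*)]
\item $\hat M_{\hat s-1}=M_{-1}$ and $\hat M_{\hat\ell+1}=M^*$.
\item $\mathfrak m(\tau)\lambda_{u_sz}=\mathfrak m(\hat\tau)\lambda_{u_sv_{s-1}}$.
Indeed, the only change in the multiset of edges is that $u_sz$ replaces
$u_sv_{s-1}$.
\item The triple $(\hat\tau,\hat s,v_{s-1})$ determines $(\tau,s,z)$, because
the discarded part of $P$ is the component of $v_{s-1}$ in
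$\hat N\oplus\hat N'$. For fixed $(\hat\tau,\hat s)$, the possible vertices
$v_{s-1}$ satisfy
\[
 \sum p_{u_s}\lambda_{u_sv_{s-1}}\le3\Lambda\log n+2\Lambda .
\]
To see this, note that they lie off $\hat P$ and are free in $\hat N'$. Fix
one preimage $\tau\in\mathcal C_R$. Apart from its $u_0$ and $v_{s-1}$, all such
vertices lie off $P$ and are free in $N'$, and $\tau$ is not exceptional.
\item For $0\le i\le\ell-s$, the load of step $\hat s+i$ of $\hat\tau$ is
within $4\Lambda$ of $\kappa_{s+i}$, and hence is at most $6R$. Off $P$, only
the status of $z$ can differ from its status in $N$. On $P$, only
$v_0,v_{s+i-1},v_{s+i},u_{\ell+1}$ can contribute to the load.
\end{enumerate}

\smallskip\noindent\emph{Congestion.}
Let $\rho_k$ be the $b$th power of the maximum of $R/2$ and the load of step
$k$ of $\hat\tau$. By (4), the numbers $\rho_{\hat s+i}$ and
$\max\{\kappa_{s+i},R/2\}^b$ agree within a factor $(1+8\Lambda/R)^b\le\ee^8$.
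So \eqref{eq:choice} gives
\[
 \Prb(s\mid\tau)\lesssim\frac{\rho_{\hat s}}{\rho_{\hat s}+\cdots+\rho_{\hat\ell}},
\]
a bound depending only on $(\hat\tau,\hat s)$. For fixed $\hat\tau$, all
possible $\hat s$ lie in the final run of steps with load at most $6R$. On
this run the $\rho_k$ differ by a factor at most $12^b$. Using
$1-1/t\le\log t$ and telescoping,
\[
 \sum_{\hat s}\frac{\rho_{\hat s}}{\rho_{\hat s}+\cdots+\rho_{\hat\ell}}
 \le1+\log(12^bn)\lesssim\log n .
\]
By (2), (3), and $\kappa_s>R/2$, the triples $(\tau,s,z)$ mapped to a given
$\hat\tau$ have total weight
\[
 \sum\mathfrak m(\tau)\,\Prb(s\mid\tau)\,\frac{p_{u_s}\lambda_{u_sz}}{\kappa_s}
 \lesssim\frac{\Lambda\log^2n}{R}\,\mathfrak m(\hat\tau).
\]
By (1) and (4), $g(M^*)-g(M_{-1})$ is the sum of $\Delta_k^R$ over the steps
$k\ge\hat s$ of $\hat\tau$, plus the increment of its final insertion.
Lemma~\ref{lem:maximal} and \eqref{eq:ends} bound the right side of
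\eqref{eq:half} by a constant times
\[
 \frac{\Lambda\log^2n}{R}\cdot\Lambda R\,\cE(g,g)=\Lambda^2\log^2n\;\cE(g,g).
\]
Summing over the classes completes the proof.
\end{proof}

\section{Discussion and open problems}

Theorem~\ref{thm:optimal} determines the worst-case order of the mixing time
at fixed activity. Theorem~\ref{thm:poly} keeps it near-linear for every
polylogarithmic activity. Two questions remain outside these results.

\paragraph{A single bound.}
We do not prove a bound of the form $\lambda^{O(1)}m\log(n/\varepsilon)$.
The exponential factor in \eqref{eq:mlsi} arises only when passing from
$\lambda$ to $\lambda_0$. The logarithms in \eqref{eq:lsi} arise from
rerouting and from large marginal ratios. We have not tried to optimize the
exponents in Theorem~\ref{thm:poly}.

\paragraph{Other Holant measures.}
The bound \eqref{eq:MY} extends to $b$-matchings~\cite[Appendix B]{MY26}.
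These form a downward-closed family, so Theorem~\ref{thm:criterion} is
available, but our proof of Lemma~\ref{lem:third} uses the recursion for unit
capacities. Does the pair-correlation condition hold for general capacities?

\begin{thebibliography}{99}\small

\bibitem{AASV21} Y.~Alimohammadi, N.~Anari, K.~Shiragur, and T.-D.~Vuong.
Fractionally log-concave and sector-stable polynomials: counting planar
matchings and more. In \emph{STOC}, 2021.

\bibitem{AJKPV22} N.~Anari, V.~Jain, F.~Koehler, H.~T.~Pham, and T.-D.~Vuong.
Entropic independence: optimal mixing of down-up random walks. In
\emph{STOC}, 2022.

\bibitem{ALS} S.~Aryan, P.~L\'opez-Rivera, and Y.~Shenfeld. Stability of Wu's
logarithmic Sobolev inequality via the Poisson--F\"ollmer process.
arXiv:2410.06117.

\bibitem{CCCYZ25} X.~Chen, Z.~Chen, Z.~Chen, Y.~Yin, and X.~Zhang. Rapid
mixing on random regular graphs beyond uniqueness. In \emph{FOCS}, 2025.

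\bibitem{CCZ26} X.~Chen, Z.~Chen, and X.~Zhang. Degree-free spectral
independence for log-concave Holant measures. arXiv:2609.18835.

\bibitem{CFJMYZ25} X.~Chen, W.~Feng, Z.~Ju, T.~Miao, Y.~Yin, and X.~Zhang.
Faster mixing of the Jerrum--Sinclair chain. arXiv:2504.02740.

\bibitem{CFYZ21} X.~Chen, W.~Feng, Y.~Yin, and X.~Zhang. Rapid mixing of
Glauber dynamics via spectral independence for all degrees. In \emph{FOCS},
2021.

\bibitem{CFYZ22} X.~Chen, W.~Feng, Y.~Yin, and X.~Zhang. Optimal mixing for
two-state anti-ferromagnetic spin systems. In \emph{FOCS}, 2022.

\bibitem{CE22} Y.~Chen and R.~Eldan. Localization schemes: a framework for
proving mixing bounds for Markov chains. In \emph{FOCS}, 2022.

\bibitem{CLV21} Z.~Chen, K.~Liu, and E.~Vigoda. Optimal mixing of Glauber
dynamics: entropy factorization via high-dimensional expansion. In
\emph{STOC}, 2021.

\bibitem{CW26} Z.~Chen and S.~Wang. High-dimensional ultra-log-concave
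distributions. arXiv:2609.23994.

\bibitem{DSC96} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev
inequalities for finite Markov chains. \emph{Ann. Appl. Probab.}
6:695--750, 1996.

\bibitem{God81} C.~D.~Godsil. Matchings and walks in graphs. \emph{J. Graph
Theory} 5:285--297, 1981.

\bibitem{JS89} M.~Jerrum and A.~Sinclair. Approximating the permanent.
\emph{SIAM J. Comput.} 18:1149--1178, 1989.

\bibitem{LZ88} T.~J.~Lyons and W.~Zheng. A crossing estimate for the canonical
process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}
157--158:249--271, 1988.

\bibitem{MY26} T.~Miao and Y.~Yin. Sampling matchings in near-linear time.
arXiv:2609.21936.

\bibitem{Mon08} A.~Montanari. Estimating random variables from random sparse
observations. \emph{Eur. Trans. Telecommun.} 19:385--403, 2008.

\bibitem{NPSS06} A.~Naor, Y.~Peres, O.~Schramm, and S.~Sheffield. Markov
chains in smooth Banach spaces and Gromov-hyperbolic metric spaces.
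\emph{Duke Math. J.} 134:165--197, 2006.

\bibitem{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global
cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

\bibitem{Rol07} A.~R\"ollin. Translated Poisson approximation using
exchangeable pair couplings. \emph{Ann. Appl. Probab.} 17:1596--1614, 2007.

\end{thebibliography}

\appendix

\section{Edge covariance with nonuniform activities}\label{app:cov}

We prove Lemma~\ref{lem:cov}. The corrected monomer statistic and the random
subsampling are taken from \cite{CCZ26} and \cite[Appendix A]{MY26}. We
include the argument to show that it needs only an upper bound on the
activities.

Let $g=\sum_ea_eX_e$, $\beta_e=\E[g\mid X_e=1]-\E g$, and
$B=\sum_eq_e\beta_e^2$. Then $\Var g=\sum_eq_ea_e\beta_e$. Put
\[
 h_u=\sum_v\lambda_{uv}p_v^u\beta_{uv},\qquad
 F=\sum_{uv\in E}\lambda_{uv}\beta_{uv}J_uJ_v-\sum_uh_uJ_u .
\]
We have $\Cov(g,\lambda_{uv}J_uJ_v)=q_{uv}(\beta_{uv}-a_{uv})$ and
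$\Cov(g,J_u)=-p_uh_u$. Hence
\begin{equation}\label{eq:covgF}
 \Cov(g,F)\ge B-\Var g .
\end{equation}

To bound $\Var F$, reveal free vertices until time $1/2$. By
\eqref{eq:first} and Lemma~\ref{lem:monomer}(c), $-H'(t)\le2H(t)/(1-t)$, so
$H(0)\le4H(1/2)$. Take $f=1+\epsilon(F-\E F)$ and let $\epsilon\to0$. This gives
$\Var F\le4\,\E\Var(F\mid S_{1/2})$. Let $\xi_u=1$ if the time of $u$ is at
most $1/2$, and $\xi_u=-1$ otherwise. Replacing each $J_u$ in $F$ by
$(1+\xi_u)J_u$ gives a function $F^*$ of $S_{1/2}$, and
\[
 F^*-F=\sum_u\xi_uA_u+\sum_{uv\in E}\xi_u\xi_v\lambda_{uv}\beta_{uv}J_uJ_v,
 \qquad A_u=J_u\sum_v\lambda_{uv}\beta_{uv}(J_v-p_v^u).
\]
The summands are orthogonal, since the signs are independent of each other
and of the matching. Lemma~\ref{lem:monomer}(b) in $G-u$ gives
$\E A_u^2\le2\lambda\sum_{e\ni u}q_e\beta_e^2$. Therefore
\[
 \Var F\le4\,\E(F^*-F)^2\le4(4\lambda B+\lambda B)=20\lambda B .
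\]
By \eqref{eq:covgF},
$B\le\Var g+\sqrt{20\lambda B\Var g}\le(1+10\lambda)\Var g+B/2$. Thus
$B\le(2+20\lambda)\Var g$. Finally, Cauchy--Schwarz gives
$(\Var g)^2\le B\sum_eq_ea_e^2$, so $\Var g\le(2+20\lambda)\sum_eq_ea_e^2$.
\qed

\end{document}
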